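\documentclass[11pt,letterpaper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\first}{\mathsf{first}}
\newcommand{\last}{\mathsf{last}}
\newcommand{\link}{\mathsf{link}}
\newcommand{\meet}{\mathsf{meet}}
\newcommand{\pos}{\mathsf{pos}}

\title{Reachability in Directed Planar Graphs Under Many Failures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We present a near-linear-size oracle for reachability in directed planar graphs under any number of failures.
Given a directed planar graph on $n$ vertices, we build in $O(n\log n)$ time a deterministic data structure of size $O(n\log n)$.
For any vertices $s,t$ and any set $F$ of $k$ vertices and arcs, it decides in $O(k^3\log^7 n)$ time whether some $s,t$-path avoids $F$.
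To our knowledge, near-linear size and polylogarithmic query time were previously achieved together only for a single failure
[Italiano, Karczmarz and Parotsidis, SODA'21; Boneh et al., STOC'25].
Already for two failures, oracles of near-linear size needed about $\sqrt{n}$ time per query
[Charalampopoulos, Mozes and Tebeka, SODA'19 \& TALG'22].

The same data structure decides whether two vertices remain strongly connected in $O(k\log^4 n)$ time, which is within a polylogarithmic factor of the time needed to read the query.
\end{abstract}


\section{Introduction}
\label{sec:intro}

A {\em reachability oracle} for a directed graph is a data structure that tells whether one given vertex can reach another.
For directed planar graphs on $n$ vertices, the problem is well understood.
Thorup~\cite{Tho04} gave an oracle of size $O(n\log n)$ with constant query time, and Holm, Rotenberg and Thorup~\cite{HRT15} reduced the size to $O(n)$.

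Much less is known when parts of the graph may fail.
Italiano, Karczmarz and Parotsidis~\cite{IKP21} handle one failed vertex or arc with $O(n\log n)$ space and $O(\log n)$ query time.
Boneh, Chechik, Golan, Mozes and Weimann~\cite{BCG25} obtained labels of polylogarithmic size, again for one failure.
For $k\geq 2$ failures, the best bounds that we know of come from oracles designed for harder problems.
The planar distance oracle of Charalampopoulos, Mozes and Tebeka~\cite{CMT22} has size $\tilde{O}(n)$ and query time $\tilde{O}(\sqrt{kn})$.
For constant $k$, their trade-off reaches polylogarithmic query time, but only with $n^{k+1+o(1)}$ space.
The randomized oracle of van den Brand and Saranurak~\cite{BS19} works in every directed graph and answers in time polynomial in $k$, but it has quadratic size.
This leaves open whether near-linear size and polylogarithmic query time can be had together, even for two failed arcs.

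In this paper, we answer the question positively for every constant, and indeed every polylogarithmic, number of failures.
Both vertices and arcs may fail, and the number of failures need not be known when the oracle is built.

Our approach resembles the algorithm of Fakcharoenphol, Laekhanukit and Sukprasert~\cite{FLS17} for finding the arcs that lie on no simple $s,t$-path.
They slice a plane graph into {\em strips} bounded by directed paths, and they reason about the {\em links} that cross a strip without ever building an $s,t$-path.
Forward links are easy to handle.
Backward links are the real obstacle, and they are shown to be useless because the embedding has no clockwise cycle.

We also slice the graph into strips, and we do so in such a way that no failure lies inside a strip.
Our graph may have cycles of both orientations, so its backward links cannot be discarded.
They can be skipped, however, once we know which vertices remain strongly connected.
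We obtain this information in the dual of a strongly connected component.
That graph has no directed cycle of either orientation, so a second slicing meets no backward links at all.

\subsection{Our Contributions}
\label{sec:contributions}

Our main result is the following.
We work on a word RAM with words of $\Theta(\log n)$ bits, and we measure size in words.

\begin{theorem}
\label{thm:reach}
Given a directed planar graph $G$ on $n$ vertices, one can build in $O(n\log n)$ time a deterministic data structure of size $O(n\log n)$ that answers the following query in $O(k^3\log^7 n)$ time:
given vertices $s,t$ and a set $F$ of $k\geq 1$ vertices and arcs, is there an $s,t$-path in $G-F$?
\end{theorem}

For constant $k\geq 2$, this lowers the query time at near-linear size from $\tilde{O}(\sqrt n)$ to polylogarithmic.
The bound is polynomially better than $\tilde{O}(\sqrt{kn})$ as long as $k\leq n^{1/5-\epsilon}$.
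On the way, we solve the strong connectivity version of the problem with a nearly optimal dependence on $k$.

\begin{theorem}
\label{thm:strong}
Given a directed planar graph $G$ on $n$ vertices, one can build in $O(n\log n)$ time a deterministic data structure of size $O(n\log n)$ that answers the following query in $O(k\log^4 n)$ time:
given vertices $x,y$ and a set $F$ of $k\geq 1$ vertices and arcs, are $x$ and $y$ strongly connected in $G-F$?
\end{theorem}

We have not tried to optimize the logarithmic factors.

\subsection{Related Work}
\label{sec:related}

In general directed graphs, oracles of linear size and constant query time are known for strong connectivity under one failure~\cite{GIP20} and for reachability from a fixed source under two failures~\cite{Cho16}.
In undirected planar graphs, Borradaile, Pettie and Wulff-Nilsen~\cite{BPW12} gave connectivity oracles for many failures.
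Failures can also be treated as updates to a fully dynamic structure.
The structures of Subramanian~\cite{Sub93} and of Diks and Sankowski~\cite{DS07} spend $\tilde{O}(n^{2/3})$ and $\tilde{O}(\sqrt n)$ time per operation, respectively.
See Karczmarz and W{\l}odarczyk~\cite{KW26} for recent progress on the dynamic problem.

Several of our tools are borrowed.
From~\cite{FLS17} we take the terms strip and link, but none of the lemmas.
Their strips are cut by right-most paths.
We need a balanced hierarchy, so we cut along the layered spanning tree of Thorup~\cite{Tho04}.
Lemmas~\ref{lem:layers} and~\ref{lem:hubs} are small adaptations of his construction.
Assembling a query from the siblings of a few root-to-leaf paths is standard~\cite{FR06,CMT22}.
The duality between strongly connected components and dual cycles is central to the decremental algorithm of Italiano, Karczmarz, {\L}\k{a}cki and Sankowski~\cite{IKLS17}.
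Face potentials and crossing numbers come from the literature on planar flows~\cite{KNK93,Eri10}.
What we add is the crossing oracle of Section~\ref{sec:acyclic}, its use for strong connectivity in Section~\ref{sec:strong}, and the reduction from reachability to strong connectivity in Section~\ref{sec:general}.


\section{Preliminaries and Background}
\label{sec:prelim}

Paths and walks are directed unless they are said to be paths or walks of a tree.
We speak of an {\em edge} when the direction of an arc is ignored.
The input graph has $O(n)$ arcs, and we fix a planar embedding of it, which can be found in linear time~\cite{HT74}.
The auxiliary graphs that we construct may have parallel arcs.
A path of a rooted tree is {\em vertical} if one of its ends is an ancestor of the other.
Lowest common ancestors can be found in $O(1)$ time after linear preprocessing~\cite{HT84}.

\subsection{Planar Duality}
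\label{sec:prelim:duality}

Let $K$ be a connected directed plane graph.
Its {\em dual} $K^*$ has a vertex for each face of $K$ and a face for each vertex of $K$.
Each arc $e$ of $K$ is crossed by an arc $e^*$ of $K^*$, directed so that the head of $e$ is on its left.
We use three standard facts.

\begin{itemize}
\item[(F1)] A directed cycle of $K^*$ corresponds to a cut of $K$ whose arcs all point the same way.
Hence, $K^*$ is acyclic whenever $K$ is strongly connected.
\item[(F2)] If $T$ is a spanning tree of a connected plane graph, then the remaining edges form a spanning tree $T^*$ on the faces, called the {\em cotree}.
A tree edge $e$ lies on the fundamental cycle of a non-tree edge $d$ if and only if $d$ is on the cotree path between the two faces of $e$.
\item[(F3)] Assign an integer flow to every oriented edge of a connected plane graph, with opposite values for opposite orientations.
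This is a circulation if and only if there is an integer function $\omega$ on the faces such that the flow on each oriented edge equals $\omega(\text{left face})-\omega(\text{right face})$.
We call $\omega$ a {\em face potential} of the circulation.
\end{itemize}

\subsection{Crossing Weights}
\label{sec:prelim:weights}

Fix a spanning tree $T$ and two faces $\tau,\tau'$ of a connected plane graph, and follow the cotree path from $\tau$ to $\tau'$.
The {\em weight} of an oriented edge is $+1$ if this path crosses it from right to left, $-1$ if the path crosses it from left to right, and $0$ otherwise.
The weight of a walk or of a circulation is the corresponding sum.

Edges of $T$ have weight zero.
So does the boundary of every face other than $\tau$ and $\tau'$.
Summing along the cotree path shows that
\begin{equation}
\label{eq:weight}
\text{a circulation with face potential $\omega$ has weight } \omega(\tau')-\omega(\tau).
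\end{equation}
Given preorder numbers on $T^*$, the weight of any oriented edge can be computed from $\tau$ and $\tau'$ in $O(1)$ time.


\section{Overview of Our Algorithm}
\label{sec:overview}

We subdivide every arc once, so that a failed arc can be replaced by its middle vertex.
We also treat each weakly connected component separately.
From now on, $G$ is connected and has no loops, and $F$ is a set of $k$ vertices.
A query vertex that belongs to $F$ gives a negative answer at once.

Sections~\ref{sec:preprocessing} and~\ref{sec:strips} build a hierarchy of strips for a plane graph $D$.
Any $k$ vertices can be placed on the boundaries of $O(k\log n)$ strips that cover $D$.
A path from a given vertex can meet only $O(1)$ directed paths, called {\em rails}, on the boundary of each strip.
The reachable part of a rail is a suffix, so a single position describes it.
We use the hierarchy for $D=G$, and also for the dual of each strongly connected component of $G$.
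The queries are then answered in three stages.

\begin{itemize}
\item {\bf The acyclic case (Section~\ref{sec:acyclic}).}
When $D$ is acyclic, we scan the rails in topological order.
This decides in polylogarithmic time whether all paths between two vertices have the same crossing weight.

\item {\bf The strongly connected case (Section~\ref{sec:strong}).}
Two vertices of a strongly connected graph are separated by $F$ exactly when a closed dual walk through failed vertices has nonzero weight.
The dual is acyclic, and $O(k\log n)$ calls to the first stage detect such a walk.

\item {\bf The general case (Section~\ref{sec:general}).}
A path may return to a rail many times, each time a little further back.
Following it link by link could take $\Omega(n)$ steps.
All these visits lie in one strongly connected component of $G-F$, so a binary search with the second stage skips them together.
\end{itemize}


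\section{Preprocessing the Plane Graph}
\label{sec:preprocessing}

In this section and the next, $D$ is a connected directed plane graph with no loops and with $m$ arcs, where $1\leq m=O(n)$.

\subsection{Centers}
\label{sec:centers}

We place a new vertex, called a {\em center}, in every face of $D$.
We add an arc, called a {\em spoke}, from the center to each corner of that face.
Let $D^+$ be the resulting plane graph.
Its faces are {\em triangles}, one for each side of each arc of $D$.
Every triangle has three distinct vertices, and every vertex lies on at least two triangles.

We need paths that may start or end at a center but may not pass through one.
Thus, we define a directed graph $A$ as follows.
It contains $D$, and it has two vertices $c^+$ and $c^-$ for each center $c$.
Each spoke from $c$ to $v$ gives the two arcs $c^+v$ and $vc^-$.
The graph $A$ need not be planar, but each of its walks is drawn along edges of $D^+$ and therefore has a weight.
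If $D$ is acyclic, then so is $A$.

\subsection{Layers}
\label{sec:layers}

The next lemma partitions the vertices of $D^+$ into numbered {\em layers}.
The vertices $c^+$ and $c^-$ inherit the layer of $c$.

\begin{lemma}
\label{lem:layers}
In $O(m)$ time, we can find a partition into layers and a rooted spanning tree $T$ of $D^+$ with the following properties.
\begin{enumerate}
\item[(a)] The layers of any two vertices on a path of $A$ differ by at most two.
\item[(b)] On a vertical path of $T$, the vertices of any one layer are consecutive.
At most one of them is a center, and the others form a directed path of $D$ made of tree edges.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a root in $D$, and let $L_0$ be the set of vertices that it reaches in $D^+$.
For odd $i$, let $L_i$ consist of the remaining vertices that can reach an earlier layer.
For even $i\geq 2$, let $L_i$ consist of the remaining vertices that are reachable from an earlier layer.
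Since $D^+$ is connected, every vertex gets a layer.
Let $T$ consist of the arcs by which these searches discover the vertices.

Consider a directed path of $D^+$ and a vertex $v$ on it with the smallest layer number $i$.
If $i$ is even, then the vertices after $v$ are in $L_i$, and those before $v$ are in $L_i\cup L_{i+1}$.
If $i$ is odd, then the same holds with before and after exchanged.
So the path lies in two consecutive layers.
A path of $A$ is such a path, possibly followed by one reversed spoke.
This proves (a).

Layer numbers do not increase towards the root of $T$.
The parent arcs of the vertices in one layer all point towards the root or all point away from it.
Hence, the part of a vertical path in one layer is a directed path of $D^+$.
A center has no incoming arc, so it can only be the first vertex of this part.
This proves (b).
\end{proof}

We define the {\em pieces} of a vertical path to be the directed paths in (b), together with the one-vertex paths $c^+$ and $c^-$ for each center $c$ on it.
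There are at most three pieces in each layer.
Every arc of a piece has weight zero, whatever $\tau$ and $\tau'$ are.

\subsection{Regions}
\label{sec:regions}

The cotree $T^*$ is a tree on the triangles, and it has maximum degree three.
A {\em region} is a set of triangles that is connected in $T^*$.
Its {\em cut edges} are the non-tree edges with exactly one side in the region.
Removing one cotree edge inside a region {\em splits} it into two regions.

\begin{lemma}
\label{lem:hierarchy}
In $O(m\log n)$ time, we can split the set of all triangles recursively down to single triangles, so that the hierarchy has depth $O(\log n)$ and every region has at most four cut edges.
\end{lemma}
\begin{proof}
If a region has at most three cut edges, then we split it so that each part has at most three quarters of its triangles.
This is possible in a tree of maximum degree three, and each part has at most four cut edges.

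If a region has four cut edges, then we view them as four pendant leaves.
The subtree spanning these leaves has two branching nodes, and we split at an edge between them.
Each part then has three cut edges.
The size thus drops by a constant factor in every two levels, and each level takes $O(m)$ time.
\end{proof}


\section{Strip Decomposition}
\label{sec:strips}

We now turn each region into a disc bounded by directed paths, and we record how paths cross it.

\subsection{Strips, Rails and Links}
\label{sec:strips:def}

Let $R$ be a region of the hierarchy other than the root.
Glue its triangles along the non-tree edges inside $R$.
Since they are glued in the pattern of a tree, the result is a disc with no inner vertices.
The boundary of this disc consists of the cut edges and, between consecutive cut edges, a walk in $T$.

Whenever one of these walks traverses an edge and immediately returns along it, we glue the two sides of that edge together, as they are glued in $D^+$.
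The result is still a disc, because a cut edge remains on the boundary.
The vertex at which the walk turned becomes an inner vertex, and all the triangles around it in $D^+$ now surround it in the disc.
When no such step is possible, each walk is a path of $T$, possibly a single vertex.
We call the final disc the {\em strip} of $R$.
It can be built with a stack in $O(|R|)$ time, and it has two properties.

\begin{itemize}
\item[(S1)] Its boundary consists of at most four cut edges and at most four paths of $T$.
\item[(S2)] If $v$ is an inner vertex, then all the triangles at $v$ belong to $R$, and $v$ has no other copy in the strip.
\end{itemize}

A vertex of $D^+$ may have several copies on the boundary of a strip.
We carry the arcs of $A$ over to the strip, replacing each copy of a center $c$ by copies of $c^+$ and $c^-$.
The copies of vertices of $A$ on the boundary are called {\em positions}.
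A position lies {\em over} the vertex of which it is a copy.

The positions are partitioned into {\em rails} as follows.
If $R$ is a single triangle, then each position is a rail by itself.
Otherwise, consider each of the paths of $T$ in (S1).
We separate its vertex closest to the root, which leaves at most two vertical paths.
The pieces of these vertical paths, and of the separated vertex, are the rails.
Every rail is a directed path that lies in one layer, and a strip has $O(1)$ rails in each layer.
For positions $p,q$ on the same rail, we write $p\preceq q$ if $p=q$ or $p$ comes before $q$.

A {\em link} is a path in a strip that has at least one arc, starts and ends at positions, and otherwise uses only inner vertices.
For a position $p$ and a rail $\beta$, we define two {\em moves}.
Either one may be undefined.

\begin{itemize}
\item $\link_\beta(p)$ is the first position of $\beta$ at which some link from a position $q\succeq p$ ends.
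Here $\beta$ and $p$ belong to the same strip.
\item $\meet_\beta(p)$ is the first position of $\beta$ that lies over the same vertex as some position $q\succeq p$.
Here $\beta$ may belong to any strip.
\end{itemize}

\begin{lemma}
\label{lem:moves}
After $O(m\log n)$ preprocessing time and space, each move can be computed in $O(1)$ time.
\end{lemma}
\begin{proof}
Fix a strip and one of its rails $\beta$.
We take the positions of $\beta$ in order and search backwards from each of them.
A search continues only through inner vertices that no earlier search for $\beta$ has visited.
In this way, every position $q$ learns the first position of $\beta$ at which a link from $q$ ends.
Taking suffix minima along the rails gives all the values $\link_\beta(p)$.

By Lemma~\ref{lem:layers}(a), the searches for $\beta$ stay within two layers of $\beta$.
Thus, each vertex is scanned for $O(1)$ rails, and each position stores $O(1)$ values.
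The cost is $O(|R|)$ for a region $R$ and $O(m\log n)$ in total.

To compute $\meet_\beta(p)$, we intersect two vertical paths of $T$, namely $\beta$ and the suffix that starts at $p$.
One lowest common ancestor query gives the two ends of the intersection.
We store each rail as an array indexed by depth, so the required position is found directly.
For rails over $c^+$ or $c^-$, an equality test suffices.
\end{proof}

\subsection{Slicing the Graph for a Query}
\label{sec:strips:slicing}

Suppose that a nonempty set $M$ of triangles has been {\em marked}.
The {\em slicing} for $M$ consists of the strips of the marked triangles and the strips of the maximal regions of the hierarchy that contain no marked triangle.
These $O(|M|\log n)$ regions partition the triangles, and we find them by walking up from the marked leaves.
The rails of a strip in a given layer can be listed in $O(\log n)$ time by binary search.

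To {\em expose} a vertex $v$, we mark both triangles at the edge between $v$ and its parent in $T$.
If $v$ is the root, then we mark any triangle at $v$.
To expose $c^+$ or $c^-$, we expose $c$.

\begin{lemma}
\label{lem:exposed}
An exposed vertex is not an inner vertex of any strip of the slicing.
Every rail of the slicing that contains a copy of it consists of a single position.
\end{lemma}
\begin{proof}
An exposed vertex $v$ lies on a marked triangle, and this triangle is a strip with no inner vertices.
By (S2), $v$ is not an inner vertex of any other strip either.

Now consider a rail with at least two positions.
It belongs to a strip with at least two triangles.
By the construction of the rails, the parent edge of each of its vertices is on the boundary of that strip, so one side of this edge is a triangle of the strip.
This cannot happen for $v$.
Either $v$ has no parent edge, or both sides of its parent edge are strips by themselves.
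\end{proof}

The next lemma lets us follow a path through the slicing while looking only at rails.

\begin{lemma}
\label{lem:trace}
Let $P$ be a path of $A$ between two exposed vertices.
Then there are positions $p_0,\ldots,p_h$ of the slicing, on rails $\beta_0,\ldots,\beta_h$, with the following properties.
\begin{enumerate}
\item[(a)] They lie over vertices of $P$, in the order of $P$, starting with its first vertex and ending with its last vertex.
\item[(b)] For each $i<h$, either $p_i$ and $p_{i+1}$ lie over the same vertex, or the part of $P$ between them is a link from $p_i$ to $p_{i+1}$.
\item[(c)] Let $p\preceq p_i$ with $i<h$.
In the first case of (b), $\meet_{\beta_{i+1}}(p)$ is defined and is $\preceq p_{i+1}$.
In the second case, the same holds for $\link_{\beta_{i+1}}(p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Cut $P$ at every vertex that is not an inner vertex of a strip.
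By Lemma~\ref{lem:exposed}, these include the two ends of $P$.
Consider one of the resulting subpaths.
If it has internal vertices, then by (S2) they all belong to one strip, and the subpath appears there as a link.
If it is a single arc, then it appears as a link in the strip of either triangle next to it.

Listing the two ends of each of these links gives (a) and (b).
If $P$ has no arcs, then we take any one position over its vertex.
Property (c) follows from the definitions of the moves with $q=p_i$.
\end{proof}

\subsection{Hubs}
\label{sec:strips:hubs}

We need one more structure, which describes the reachability among many centers concisely.
It is Thorup's oracle~\cite{Tho04} applied to $A$.
We include the proof because $A$ itself may not be planar.

\begin{lemma}
\label{lem:hubs}
In $O(m\log n)$ time, we can compute a family of disjoint paths of $A$, called {\em hubs}, each of which is a piece of a vertical path.
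We can also compute, for every vertex $v$ of $A$, vertices $\first_v(\gamma)$ and $\last_v(\gamma)$ on hubs $\gamma$, with the following properties.
\begin{enumerate}
\item[(a)] For each $v$, only $O(\log n)$ of these values are defined.
When they are defined, $v$ reaches $\first_v(\gamma)$ and $\last_v(\gamma)$ reaches $v$.
\item[(b)] Every $u,v$-path of $A$ contains a vertex $q$ of some hub $\gamma$ such that $\first_u(\gamma)\preceq q\preceq\last_v(\gamma)$ in the order of $\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a region $R$ that is not a leaf of the hierarchy, let $d_R$ be the edge at which it is split.
For any region $R$, let $U_R$ be the set of all ancestors in $T$ of the ends of the edges $d_{R'}$, where $R'$ ranges over the regions that properly contain $R$.
Here a vertex counts as its own ancestor.
Let $V_R$ be the set of vertices on triangles of $R$ that are not in $U_R$.

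We claim that all the triangles at a vertex $v\in V_R$ belong to $R$.
Otherwise, some edge at $v$ has exactly one side in $R$.
By (F2), this edge lies on the fundamental cycle of a cut edge of $R$, and then $v\in U_R$.
The claim implies that $V_R$ is empty when $R$ is a leaf.

Now let $R$ have children $R_1$ and $R_2$.
Walk from each end of $d_R$ towards the root, stopping before any vertex of $U_R$ or any vertex already visited.
By the claim, the visited vertices form a subset $Q_R$ of $V_R$, which is the union of at most two disjoint vertical paths.
Also by the claim, $V_R-Q_R$ is the disjoint union of $V_{R_1}$ and $V_{R_2}$, and no edge joins these two sets.

The hubs are the pieces of the vertical paths of all the sets $Q_R$.
For a hub $\gamma$ in $Q_R$ and a vertex $v$ in $V_R$, let $\first_v(\gamma)$ be the first vertex of $\gamma$ that $v$ reaches inside $V_R$.
Let $\last_v(\gamma)$ be the last vertex of $\gamma$ that reaches $v$ inside $V_R$.
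By Lemma~\ref{lem:layers}(a), each vertex has $O(1)$ defined values at each level, which gives (a).
Searching from the vertices of each hub in order, as in Lemma~\ref{lem:moves}, computes the values in $O(m)$ time per level.

Finally, every path lies in $V_R$ for the root region $R$.
If a path lies in $V_R$ and avoids $Q_R$, then it lies in $V_{R_1}$ or in $V_{R_2}$.
Hence, for some region $R$, it lies in $V_R$ and contains a vertex $q$ of $Q_R$.
This vertex satisfies (b).
\end{proof}


\section{The Acyclic Case: Comparing the weights of all paths between two vertices}
\label{sec:acyclic}

In this section, $D$ is acyclic and there are no failures.
The two triangles that define the weights are part of the query.

\begin{lemma}
\label{lem:crossing-oracle}
Let $D$ be acyclic.
After $O(m\log n)$ preprocessing time and space, the following query can be answered in $O(\log^3 n)$ time.
Given triangles $\tau,\tau'$ and vertices $a,b$ of $A$ such that $a$ reaches $b$, decide whether all $a,b$-paths of $A$ have the same weight, and if so, return that weight.
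\end{lemma}

We expose $a$ and $b$, mark $\tau$ and $\tau'$, and take the resulting slicing.
It has $O(\log n)$ strips.
We first show that the weight of a link depends only on the rails that it joins.

\begin{lemma}
\label{lem:link-weight}
Let $\beta$ and $\beta'$ be rails of one strip of this slicing.
All links from $\beta$ to $\beta'$ have the same weight $\delta(\beta,\beta')$, which can be computed in $O(1)$ time.
\end{lemma}
\begin{proof}
If the strip is a marked triangle, then the rails are single positions and there is at most one such link, which is a single arc.

Otherwise, the strip contains neither $\tau$ nor $\tau'$, so the boundary of each of its triangles has weight zero.
The strip is a disc.
Hence, there is a function $\varphi$ on its vertices such that every oriented edge from $u$ to $v$ has weight $\varphi(v)-\varphi(u)$.
Tree edges have weight zero, so $\varphi$ is constant on each of the paths in (S1), and in particular on each rail.
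Therefore, every link from $\beta$ to $\beta'$ has weight $\varphi(\beta')-\varphi(\beta)$.
We obtain this number by walking around the boundary from $\beta$ to $\beta'$ and adding the weights of at most four cut edges.
\end{proof}

\subsection{The Algorithm}

We keep only the rails within two layers of $a$, of which there are $O(\log n)$.
A {\em token} is a pair $(p,w)$ of a position and an integer.
We store tokens in a priority queue, keyed by a fixed topological order of $A$.
Initially, the queue holds $(p,0)$ for every position $p$ over $a$.

While the queue is not empty, we extract a token $(p,w)$ with the smallest key.
Let $\beta$ be the rail of $p$.
If $\beta$ has already accepted two tokens, or a token with weight $w$, then we discard $(p,w)$.
Otherwise, $\beta$ {\em accepts} it, and for every kept rail $\beta'$ we insert the tokens
\[
\bigl(\link_{\beta'}(p),\ w+\delta(\beta,\beta')\bigr)
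\quad\text{and}\quad
\bigl(\meet_{\beta'}(p),\ w\bigr),
\]
whenever the moves are defined.

At the end, we collect the weights accepted by the rails over $b$.
If there is only one distinct weight, then we return it.
Otherwise, we report that the weights are not all the same.

\subsection{Analysis (Proof of Lemma~\ref{lem:crossing-oracle})}

\paragraph*{Correctness.}
For every token $(p,w)$, there is a path of weight $w$ from $a$ to the vertex under $p$.
This follows by induction from Lemma~\ref{lem:link-weight}, because moving along a rail adds no weight.
In particular, every weight collected at $b$ is the weight of an $a,b$-path.

A move leads to a vertex that is reachable from the current one.
Thus, the keys of the extracted tokens never decrease.
Each rail is a directed path, so its tokens are extracted in the order of the rail.

Now take any $a,b$-path $P$, and let $p_0,\ldots,p_h$ and $\beta_0,\ldots,\beta_h$ be as in Lemma~\ref{lem:trace}.
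All these rails are kept, by Lemma~\ref{lem:layers}(a).
Let $w_i$ be the weight of $P$ up to $p_i$.
We claim that for every $i$,
\begin{quote}
among the tokens that $\beta_i$ accepts at positions $\preceq p_i$, either one has weight $w_i$, or there are two with distinct weights.
\end{quote}

It suffices to show that such a token, or such a pair of tokens, is {\em inserted} at positions $\preceq p_i$.
Indeed, a token is discarded only when its rail has already accepted the same weight or two distinct weights, and those tokens are at positions that are no later.
For $i=0$, the required token is in the initial queue.

Suppose that the claim holds for some $i<h$.
By Lemma~\ref{lem:trace}(c), each token accepted at a position $\preceq p_i$ inserts a token at a position $\preceq p_{i+1}$.
The weight changes by exactly $w_{i+1}-w_i$, since this difference is $0$ in the case of $\meet$ and $\delta(\beta_i,\beta_{i+1})$ in the case of $\link$.
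So weight $w_i$ becomes $w_{i+1}$, and distinct weights stay distinct.
This proves the claim.

By Lemma~\ref{lem:exposed}, the rail $\beta_h$ is a single position over $b$.
Hence, we collect either the weight of $P$ or two distinct weights.
As $P$ was arbitrary, the answer is correct.

\paragraph*{Running time.}
Listing the rails takes $O(\log^2 n)$ time.
At most $O(\log n)$ tokens are accepted, and each of them inserts $O(\log n)$ tokens.
The $O(\log^2 n)$ queue operations take $O(\log^3 n)$ time.
\qed


\section{The Strongly Connected Case: Deciding whether two vertices stay in one component}
\label{sec:strong}

In this section, we prove Theorem~\ref{thm:strong}.
The answer is trivial if $x=y$ or if $x$ and $y$ lie in different strongly connected components of $G$.
Otherwise, every closed walk through both of them stays in their component $K$.
So we may replace $G$ by $K$ and $F$ by $F\cap V(K)$.

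For every component $K$ with at least two vertices, we build the structures of Sections~\ref{sec:preprocessing}--\ref{sec:acyclic} for $D=K^*$.
This graph is connected, and by (F1) it is acyclic, so it has no loops.
The total time and space are $O(n\log n)$.

The centers of $D^+$ correspond to the vertices of $K$, and we identify the two.
Each arc $e=uv$ of $K$ gives two triangles, one on each side of $e^*$.
The one on the left has center $v$, and we call it the {\em head triangle} of $e$.
The one on the right has center $u$, and we call it the {\em tail triangle} of $e$.
Every triangle arises in this way exactly once.

\subsection{Closed Walks Through Failed Vertices}

Let $A_F$ be the graph obtained from $A$ by identifying $c^+$ with $c^-$ for every $c\in F$.
Thus, a walk in $A_F$ may pass through failed centers and through no others.
We define the weights by a triangle $\tau$ at the center $x$ and a triangle $\tau'$ at the center $y$.

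\begin{lemma}
\label{lem:duality}
The vertices $x,y\notin F$ are strongly connected in $K-F$ if and only if every closed walk of $A_F$ has weight zero.
\end{lemma}
\begin{proof}
Suppose that $x$ and $y$ are strongly connected in $K-F$.
A closed walk of $A_F$ defines a circulation in $D^+$.
Let $\omega$ be its face potential.
The walk uses no spoke at a center $v\notin F$, so $\omega$ takes a single value $\omega(v)$ on all the triangles at $v$.

For an arc $e=uv$ of $K-F$, the difference $\omega(v)-\omega(u)$ is the number of times that the walk uses $e^*$.
Hence, $\omega$ never decreases along a path of $K-F$.
It follows that $\omega(x)=\omega(y)$, and the walk has weight zero by~\eqref{eq:weight}.

Conversely, suppose that one of $x,y$ does not reach the other in $K-F$.
Let $X$ be the set of vertices that it does reach.
We define $\omega$ on the triangles as follows.
\begin{itemize}
\item At a center $v\notin F$, every triangle gets the value $1$ if $v\in X$ and the value $0$ otherwise.
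\item At a center $v\in F$, head triangles get the value $1$ and tail triangles get the value $0$.
\end{itemize}
For every arc $e$ of $K$, the value of its head triangle is at least the value of its tail triangle.
This is immediate if an end of $e$ has failed.
Otherwise, it holds because no arc of $K-F$ leaves $X$.

Thus, the circulation with face potential $\omega$ uses the arcs of $D$ only in their own direction.
It uses spokes only at failed centers, where $A_F$ allows both directions.
So it decomposes into closed walks of $A_F$.
Its total weight is $\pm1$ by~\eqref{eq:weight}, and therefore one of these walks has nonzero weight.
\end{proof}

\subsection{A Small System of Equations}

We could test the condition of Lemma~\ref{lem:duality} by comparing paths between all pairs of failed centers.
The hubs reduce the number of pairs from $k^2$ to $O(k\log n)$.

We build a directed graph $\Gamma$.
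It has a node for each $c\in F$.
It also has a node, called a {\em point}, for each vertex of $A$ of the form $\first_{c^+}(\gamma)$ or $\last_{c^-}(\gamma)$ with $c\in F$.
Its arcs are of three kinds:
\begin{itemize}
\item an {\em outgoing} arc from $c$ to each defined $\first_{c^+}(\gamma)$;
\item an {\em incoming} arc from each defined $\last_{c^-}(\gamma)$ to $c$;
\item an arc from each point to the next point on the same hub.
\end{itemize}
The graph $\Gamma$ has size $O(k\log n)$, and each of its arcs represents a walk of $A_F$, possibly with no arcs.
An outgoing or incoming arc is {\em active} if both of its ends lie in the same strongly connected component of $\Gamma$.

Let $\Sigma$ be a strongly connected component of $\Gamma$, and let $\gamma$ be a hub that contains a point of $\Sigma$.
Let $\ell(\Sigma,\gamma)$ and $r(\Sigma,\gamma)$ be the first and the last such points.
We introduce an unknown $\psi(\Sigma,\gamma)$ for each such pair and an unknown $\psi(c)$ for each $c\in F$.
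Each active arc in $\Sigma$ between a node $c\in F$ and a point on $\gamma$ gives one condition.

\begin{itemize}
\item[(C1)] If the arc is outgoing, then every path of $A$ from $c^+$ to $r(\Sigma,\gamma)$ has weight $\psi(\Sigma,\gamma)-\psi(c)$.
\item[(C2)] If the arc is incoming, then every path of $A$ from $\ell(\Sigma,\gamma)$ to $c^-$ has weight $\psi(c)-\psi(\Sigma,\gamma)$.
\end{itemize}

In both cases, at least one such path exists, by Lemma~\ref{lem:hubs}(a) and because a hub is a directed path.

\begin{lemma}
\label{lem:equations}
Every closed walk of $A_F$ has weight zero if and only if some choice of $\psi$ satisfies all the conditions (C1) and (C2).
\end{lemma}
\begin{proof}
Suppose that every closed walk has weight zero.
Then there is a function $\psi$ on the vertices of $A_F$ such that each arc $uv$ inside a strongly connected component has weight $\psi(v)-\psi(u)$.
All the nodes of a component $\Sigma$ of $\Gamma$ lie in one strongly connected component of $A_F$, and so does every path between two of them.
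In particular, $\psi$ is constant on the part of $\gamma$ from $\ell(\Sigma,\gamma)$ to $r(\Sigma,\gamma)$, since its arcs have weight zero.
Taking this constant as $\psi(\Sigma,\gamma)$ satisfies all the conditions.

Conversely, suppose that $\psi$ satisfies the conditions, and let $W$ be a closed walk of $A_F$ with at least one arc.
Since $A$ is acyclic, $W$ passes through $F$.
We cut it at these visits into paths of $A$.
Consider one of them, say a path $P$ from $c_1^+$ to $c_2^-$.
By Lemma~\ref{lem:hubs}(b), $P$ contains a vertex $q$ of a hub $\gamma$ with
\[
\first_{c_1^+}(\gamma)\preceq q\preceq \last_{c_2^-}(\gamma).
\]
So $\Gamma$ has a walk from $c_1$ to $c_2$ through these two points.
The walks obtained from all the parts of $W$ form a closed walk of $\Gamma$.
Hence, they lie in a single component $\Sigma$, their outgoing and incoming arcs are active, and $\ell(\Sigma,\gamma)\preceq q\preceq r(\Sigma,\gamma)$.

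Extend the part of $P$ up to $q$ along $\gamma$ until $r(\Sigma,\gamma)$.
This does not change its weight, which by (C1) is $\psi(\Sigma,\gamma)-\psi(c_1)$.
Likewise, prefix the part of $P$ from $q$ onwards with the part of $\gamma$ from $\ell(\Sigma,\gamma)$ to $q$.
By (C2), its weight is $\psi(c_2)-\psi(\Sigma,\gamma)$.
Therefore, $P$ has weight $\psi(c_2)-\psi(c_1)$, and these weights sum to zero around $W$.
\end{proof}

\subsection{The Algorithm (Proof of Theorem~\ref{thm:strong})}

We build $\Gamma$ by sorting the points on each hub, and we compute its strongly connected components.
This takes $O(k\log^2 n)$ time.
For each of the $O(k\log n)$ conditions, we call Lemma~\ref{lem:crossing-oracle} on the two vertices that it names.

If some call finds paths of different weights, then the conditions cannot be satisfied.
Otherwise, each condition prescribes the difference of two unknowns, and one graph search decides whether these equations are consistent.
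By Lemmas~\ref{lem:duality} and~\ref{lem:equations}, $x$ and $y$ are strongly connected in $K-F$ exactly when the conditions can be satisfied.
The total time is $O(k\log^4 n)$.
\qed


\section{The General Case: Deciding whether one vertex reaches another}
\label{sec:general}

We now prove Theorem~\ref{thm:reach}.
In addition to the data structure of Theorem~\ref{thm:strong}, we store the strips of $D=G$.
This again takes $O(n\log n)$ time and space.

Given a query, we expose $s$, $t$ and all the vertices of $F$.
The slicing has $O(k\log n)$ strips.
A rail of the slicing is {\em usable} if it lies within two layers of $s$ and contains no copy of a center or of a failed vertex.
Let $N=O(k\log n)$ be the number of usable rails.

By Lemma~\ref{lem:exposed}, failed vertices occur only as rails with a single position.
This has two consequences.
\begin{itemize}
\item[(U1)] Every link between usable rails is a walk in $G-F$.
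\item[(U2)] Every position over a vertex that $s$ reaches in $G-F$ lies on a usable rail.
\end{itemize}
For (U1), note that a link cannot pass through a center.
For (U2), we also use Lemma~\ref{lem:layers}(a).

\subsection{The Algorithm}

For each usable rail $\beta$, we maintain a position $\pos(\beta)$, which may be undefined.
Initially, it is defined exactly for the rails over $s$, each of which has only one position.
We perform $N$ rounds, and each round has two steps.

\begin{itemize}
\item {\bf Step 1: Move.}
For each usable rail $\beta$ whose position $p=\pos(\beta)$ is defined at the start of the round, and for each usable rail $\beta'$, we compute $\link_{\beta'}(p)$ and $\meet_{\beta'}(p)$.
We then set $\pos(\beta')$ to the earliest of its old value and all the values found on $\beta'$.

\item {\bf Step 2: Pull back.}
We replace each defined $\pos(\beta)$ by the first position of $\beta$ that is strongly connected to it in $G-F$.
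\end{itemize}

We answer that $s$ reaches $t$ if and only if, at the end, the position of some rail over $t$ is defined.

A usable rail is a directed path of $G-F$, so it meets each strongly connected component of $G-F$ in an interval.
Thus, we can carry out Step~2 on one rail by binary search, with $O(\log n)$ calls to Theorem~\ref{thm:strong}.

\subsection{Correctness}

By (U1) and induction, every defined position lies over a vertex that $s$ reaches in $G-F$.
So a positive answer is correct.

Now suppose that $G-F$ has an $s,t$-path $P$.
Let $p_0,\ldots,p_h$ and $\beta_0,\ldots,\beta_h$ be as in Lemma~\ref{lem:trace}.
All these rails are usable by (U2).
We say that an index $i$ is {\em covered} if $\pos(\beta_i)$ is defined and $\pos(\beta_i)\preceq p_i$.
Positions only move backwards, so a covered index stays covered.
The next lemma shows that one pull-back accounts for every later return of $P$ to the same rail.

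\begin{lemma}
\label{lem:pull-back}
The following holds initially and at the end of each round.
If $i$ is covered, $j>i$ and $\beta_j=\beta_i$, then $j$ is covered.
\end{lemma}
\begin{proof}
Initially, only rails with a single position have $\pos$ defined, and the statement is trivial.
At the end of a round, let $p=\pos(\beta_i)$, and suppose that $j$ is not covered.
Then $p_j$ comes strictly before $p$ on the rail, and $p\preceq p_i$.
In $G-F$, we can go from $p_j$ to $p$ and on to $p_i$ along the rail, and from $p_i$ back to $p_j$ along $P$.
Hence, $p_j$ is strongly connected to $p$.
This contradicts Step~2, after which $p$ is the first position of the rail in its component.
\end{proof}

Let $i_0=0$, which is covered initially.
Given $i_z$, let $j_z$ be the last index with $\beta_{j_z}=\beta_{i_z}$, and if $j_z<h$, let $i_{z+1}=j_z+1$.
If $i_z$ is covered after $z$ rounds, then so is $j_z$, by Lemma~\ref{lem:pull-back}.
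By Lemma~\ref{lem:trace}(c), Step~1 of the next round then covers $i_{z+1}$.

The rails $\beta_{i_0},\beta_{i_1},\ldots$ are distinct, so $j_z=h$ for some $z<N$.
Therefore, $h$ is covered at the end.
By Lemma~\ref{lem:exposed}, $\beta_h$ is a single position over $t$, and the algorithm answers positively.

\subsection{Running Time Analysis}

We list the usable rails in $O(k\log^2 n)$ time.
By Lemma~\ref{lem:moves}, Step~1 takes $O(N^2)$ time per round.
Step~2 makes $O(N\log n)$ calls to Theorem~\ref{thm:strong} per round, and each call takes $O(k\log^4 n)$ time.
Over all $N$ rounds, the total is
\[
O\bigl(N^3+N^2\log n\cdot k\log^4 n\bigr)=O(k^3\log^7 n).
\]
This completes the proof of Theorem~\ref{thm:reach}.
\qed


\section{Conclusions and Open Problems}

We have shown that $O(n\log n)$ space suffices to answer reachability queries in a directed planar graph under $k$ failures, in time polynomial in $k$ and $\log n$.
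The oracle slices the graph twice.
The slicing of the dual has no backward links and identifies the strongly connected components.
These components then let us skip the backward links in the slicing of the graph itself.

Several questions remain.
The dependence on $k$ is linear for strong connectivity, but our bound for reachability is cubic, and we do not know whether $\tilde{O}(k)$ is possible there.
Our queries read tables at positions that depend on the whole query, so the oracle is not a labeling scheme.
It would be interesting to extend the labels of~\cite{BCG25} to many failures.
Finally, a pull-back loses all information about lengths, so approximate distances under many failures seem to require a further idea.


\end{document}
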